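# Ideal spatial adaptation by adaptive sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existing gains in rate from adaptive sensing in nonparametric regression rest on structural assumptions, which ensure that the rough parts of a function can be found. We show that in $L^q$ loss, $q\le 2$, no such assumption is needed. We give an algorithm which, for every bounded function, mimics an oracle knowing both the best partition for piecewise-polynomial estimation and the best design for that partition. In $q$th-power risk, the price is a constant for $q<2$, $\log n$ for $q=2$, and $n^{q/2-1}$ for $q>2$; each is optimal. We also obtain honest confidence balls which adapt to every bounded function, and the exact minimax rates for piecewise-constant and piecewise-smooth functions, settling a problem of Castro, Willett and Nowak.

*Mathematics subject classification.* 62G08 (primary); 62L05, 62G15, 62C20 (secondary).

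*Keywords.* Active learning, sequential design, oracle inequality, spatial adaptation, tree approximation.

## 1 Introduction

When measurements are expensive, an experimenter may wish to look at the data gathered so far before deciding where to measure next. This is known as adaptive sensing, sequential design or active learning. We will study it in the regression model
$$Y_i=f(x_i)+\varepsilon_i,\qquad \varepsilon_i\overset{\text{i.i.d.}}{\sim}N(0,\sigma^2),\qquad 1\le i\le n,$$
where $f:[0,1)^d\to\mathbb R$ is unknown, and each $x_i$ may depend on the earlier data.

For a uniform design, Donoho and Johnstone (1994) set the standard for spatial adaptation. A single estimator can do almost as well, at every function, as an oracle which knows where that function is rough (see also Donoho, 1997). An oracle which also chose the design could do much better, by moving observations to the rough regions. It is natural to ask whether adaptive sensing can mimic this stronger oracle.

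The obstacle is that a rough region must be found before it can be sampled, and previous work has dealt with this by assumption. Korostelev (1999) and Hall and Molchanov (2003) treat a single regular edge. Castro, Willett and Nowak (2006) treat piecewise-constant functions whose edges are "cusp-free", and so visible at coarse scales. Bull (2013) obtains improved rates in local uniform loss for "detectable" functions, whose large wavelet coefficients have large ancestors, and shows that sparsity alone is not enough. Simchowitz et al. (2018) give function-specific bounds under convexity. Optimal designs have also been studied for random trees (Goetz, Tewari and Zimmerman, 2018), and for local polynomials at a fixed smooth function (Panknin, Müller and Nakajima, 2021), where the gains are in constants.

We will assume only that $f$ is bounded. Our main result, Theorem 6, compares the risk $\mathbb E\|\hat f_n-f\|_q^q$ of one algorithm with that of the oracle. For $q=2$, it reads
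$$\mathbb E\|\hat f_n-f\|_2^2\lesssim\inf_{\mathcal P}\Big\{\|f-f_{\mathcal P}\|_2^2+\frac{\log n}{n}\Big(\sum_{Q\in\mathcal P}|Q|^{1/2}\Big)^2\Big\},$$
where $\mathcal P$ ranges over partitions into dyadic cubes, and $f_{\mathcal P}$ is the best piecewise-polynomial approximation on $\mathcal P$. In the classical inequality, the squared sum is replaced by the number of cubes, which can be larger by a power of $n$.

We will determine, for every $q\in[1,\infty)$, the order of the smallest factor within which the oracle can be mimicked.

| | $1\le q<2$ | $q=2$ | $2<q<\infty$ |
|---|---|---|---|
| adaptive sensing (exact order) | $1$ | $\log n$ | $n^{q/2-1}$ |
| any fixed design (lower bound) | $n^{q^2/(2q+4)}$ | $n^{1/2}$ | $n^{q^2/(2q+4)}$ |

The transition has a simple explanation. A feature of height $h$, occupying a fraction $v$ of a region, has $L^q$ size $\delta=hv^{1/q}$ there. Finding it takes about $1/(h^2v)=\delta^{-2}v^{2/q-1}$ observations. When $q\le2$, this is no more than the cost $\delta^{-2}$ of estimating a constant to the same accuracy, so every feature which matters can be found. When $q>2$, this fails, and the oracle can be matched only under some further condition, of the kind Bull imposes in uniform loss.

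As an application, we will consider functions which are constant, or $s$-smooth, away from a set of dimension $d-1$. In the first case, Castro, Willett and Nowak (2006) prove the lower bound $n^{-1/(d-1)}$ in squared $L^2$ loss. For cusp-free edges they attain $(n/\log n)^{-1/(d-1+1/d)}$, with an exponent that can be improved by using more stages. In the second case, they conjecture the rate $n^{-2s/(2s+d)}+n^{-1/(d-1)}$. We will prove this conjecture, with no condition on cusps and no logarithmic loss. Their piecewise-constant bound turns out to be exact for $d\ge3$, but for $d=2$ the true rate is $(\log n)^3/n$.

Our methods draw on several earlier ideas. Adaptive dyadic splitting goes back to Birman and Solomyak (1967). Our rule for ending the splitting is a randomised counterpart of the modified errors of Binev and DeVore (2004) and Binev (2018), who assume that local errors are known. Our search for lack of fit is related to distilled sensing and sequential thresholding (Haupt, Castro and Nowak, 2011; Malloy and Nowak, 2014), and to the most-biased-coin problem, where the cost $1/(h^2v)$ is familiar (Jamieson, Haas and Recht, 2016).

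Section 2 gives the algorithm, Section 3 states our results, and Section 4 comments on implementation. Proofs are in Appendix A.

## 2 The adaptive-sensing algorithm

The algorithm fits a polynomial on a cube, tests the fit, and splits the cube if the test rejects. We first explain what is done on one cube, and then how the cubes are chosen.

We rescale so that $\sigma=1$, and let $\mathcal F$ be the set of Borel functions $f:[0,1)^d\to[-M,M]$. We fix a loss exponent $q\in[1,\infty)$, and set
$$\gamma:=2/(q+2).$$
An *adaptive-sensing algorithm* takes at most $n$ observations, and returns an estimate $\hat f_n$. It may be randomised, and may repeat design points.

Our algorithm has three parameters: a polynomial order $N\ge1$; an exponent $p\in[1,q]$, which we usually take equal to $q$; and a large constant $A$, fixed in Lemma 14. Both $A$ and the constants in $\lesssim$ and $\asymp$ depend only on $d,q,M,N$ and $p$, unless we say otherwise.

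### 2.1 Estimating and testing on a cube

A dyadic cube of *level* $j$ is a set $Q=2^{-j}(k+[0,1)^d)\subseteq[0,1)^d$, $k\in\mathbb Z^d$. We write $|Q|$ for its volume, and $\|\cdot\|_{u,Q}$ for the $L^u$ norm under the uniform probability measure on $Q$. Each operation below takes a real *effort* $m\ge1$, and aims at accuracy $m^{-1/2}$.

**Fits.** Let $(\phi_l)$ be a basis of the polynomials of degree less than $N$, orthonormal for $\|\cdot\|_{2,Q}$. Observe $f$ at $\lfloor m\rfloor$ independent uniform points of $Q$, and form
$$\tilde P:=\sum_l\Big(\frac1{\lfloor m\rfloor}\sum_iY_i\phi_l(x_i)\Big)\phi_l.$$
The *fit* $\hat f_Q$ is $\tilde P$, truncated to $[-M,M]$.

**Probes.** Let $\tilde f:Q\to[-M,M]$ be given, and define $z$ by $\mathbb P(|N(0,1)|>z)=2^{-p}$. To *probe* $\tilde f$, draw one uniform point $x\in Q$, and carry out rounds $i=0,\dots,\lfloor\log_4m\rfloor-1$. In round $i$, take $4^i$ new observations at $x$, with mean $\bar Y$, and abandon the probe if
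$$2^i|\bar Y-\tilde f(x)|\le z.$$
If the probe is never abandoned (in particular, if there are no rounds), we say it *fires*.

We will see that a probe fires with probability of order $m^{-p/2}+\|f-\tilde f\|_{p,Q}^p$. The expected number of observations per firing is at most of order
$$c(m):=\begin{cases}m,&p<2,\\ m\log(em),&p=2,\\ m^{p/2},&p>2.\end{cases}$$

**Tests.** To *test* $\tilde f$, repeat the following two steps until a decision is reached.

1. With probability $A/(A+m^{p/2})$, accept.
2. Otherwise, probe $\tilde f$, and reject if the probe fires.

If the test is ever about to use more than $Ac(m)$ observations, it stops and rejects.

The test is deliberately soft: it accepts a poor fit with probability inversely proportional to the error. This limits the effort spent following one feature through many levels, and avoids a logarithmic loss.

### 2.2 Choosing the cubes

We work in stages $J=0,1,\dots$, each using new observations. In stage $J$, a cube $Q$ is given effort
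$$m_Q:=(|Q|/\lambda_J)^\gamma,\qquad\lambda_J:=2^{-Jd}.$$
Since $1/\gamma=1+q/2$, we have
$$|Q|\,m_Q^{-q/2}=\lambda_Jm_Q,\tag{1}$$
so the loss we aim for on each cube is proportional to the effort spent there.

We assume $n\ge A+4$, and define the total effort $\bar n\ge1$ by $(A+4)c(\bar n)=n$.

> **Algorithm 1.** For $J=0,1,2,\dots$:
>
> 1. Start a queue containing only $[0,1)^d$.
> 2. While the queue is non-empty, remove its first cube $Q$. If adding $m_Q$ would take the effort of all visits so far, over all stages, above $\bar n$, stop and return $\hat f_n$. Otherwise, *visit* $Q$:
>    - compute the fit $\hat f_Q$, with effort $m_Q$;
>    - if $Q$ has level $J$, accept it; if not, test $\hat f_Q$, with effort $m_Q$;
>    - if the test rejects, append the $2^d$ children of $Q$ to the queue, in a fixed order.
> 3. Set $\hat f_n:=\sum\hat f_Q1_Q$, summing over the cubes accepted in this stage.

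Stage 0 has effort 1, so is always completed. A visit uses at most $(A+1)c(m_Q)$ observations, and $c$ is superadditive, so the algorithm uses at most $(A+1)c(\bar n)$ in total. We keep the remaining $3c(\bar n)$ for a confidence set.

## 3 Theoretical results

We first define the risk of the oracle, and give limits on how closely it can be approached. We then show that Algorithm 1 attains these limits, and apply it to piecewise-smooth functions.

### 3.1 The ideal risk

By a *partition*, we mean a finite partition $\mathcal P$ of $[0,1)^d$ into dyadic cubes. Its bias at $f$ is
$$B(\mathcal P):=\sum_{Q\in\mathcal P}B(Q),\qquad B(Q):=\inf_{\deg P<N}\int_Q|f-P|^q.$$
If we place $n_Q$ observations in each cube, the stochastic error is of order $\sum_Q|Q|n_Q^{-q/2}$. Subject to $\sum_Qn_Q=n$, this is smallest when $n_Q\propto|Q|^\gamma$. It then equals $(D(\mathcal P)/n)^{q/2}=W(\mathcal P)^{1/\gamma}n^{-q/2}$, where
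$$W(\mathcal P):=\sum_{Q\in\mathcal P}|Q|^\gamma,\qquad D(\mathcal P):=W(\mathcal P)^{1/(1-\gamma)}.$$

**Definition 1.** The *ideal risk* at $f\in\mathcal F$ is
$$R_n(f):=\inf_{\mathcal P}\big\{B(\mathcal P)+(D(\mathcal P)/n)^{q/2}\big\}.$$

The quantity $\log D(\mathcal P)$ is the Rényi entropy of order $\gamma$ of the volumes $|Q|$. Thus $1\le D(\mathcal P)\le\#\mathcal P$, with equality on the right only when all the cubes have the same size. In one dimension, the restriction to dyadic partitions costs only a constant.

**Proposition 2.** *If $d=1$, allowing arbitrary finite partitions into intervals in Definition 1 changes $R_n(f)$ by at most a constant factor.*

As an illustration, take $q=2$, and the Doppler-type function $f(x)=\sqrt x\sin(1/x)$. Intervals of length about $\rho x^{2-1/(2N)}$ near $x\ge\rho^N$ give $B\lesssim\rho^{2N}$ and $D\lesssim1/\rho$. Hence $R_n(f)\lesssim n^{-2N/(2N+1)}$, as though $f$ were smooth. In contrast, $K$ polynomial pieces always leave a bias $\gtrsim K^{-2}$, so the classical ideal risk $\inf\{B(\mathcal P)+\#\mathcal P/n\}$ is at least of order $n^{-2/3}$.

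Our next result justifies the name: even an algorithm told the partition cannot improve on the ideal risk.

**Theorem 3.** *Let $\mathcal P$ be a partition, $\epsilon\ge0$, and $\mathcal F(\mathcal P,\epsilon):=\{f\in\mathcal F:B(\mathcal P)\le\epsilon\}$. Every adaptive-sensing algorithm satisfies*
$$\sup_{f\in\mathcal F(\mathcal P,\epsilon)}\mathbb E\|\hat f_n-f\|_q^q\gtrsim\sup_{f\in\mathcal F(\mathcal P,\epsilon)}R_n(f).$$

### 3.2 Limits on mimicking the oracle

Call a design *fixed* if it is chosen, possibly at random, before any observations are made. Such designs miss the ideal risk by a power of $n$.

**Theorem 4.** *For $n$ large, every estimator based on a fixed design satisfies*
$$\sup_{f\in\mathcal F}\frac{\mathbb E\|\hat f_n-f\|_q^q}{R_n(f)}\gtrsim n^{q^2/(2q+4)}.$$

For adaptive designs, the relevant factor is
$$\Lambda_n:=\begin{cases}1,&q<2,\\ \log(en),&q=2,\\ n^{q/2-1},&q>2.\end{cases}$$

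**Theorem 5.** *For $n$ large, every adaptive-sensing algorithm satisfies*
$$\sup_{f\in\mathcal F}\frac{\mathbb E\|\hat f_n-f\|_q^q}{R_n(f)}\gtrsim\Lambda_n.$$

### 3.3 Attaining the ideal risk

Our main result is that this bound is attained for every $q$.

**Theorem 6.** *Algorithm 1, with $p=q$, satisfies*
$$\mathbb E\|\hat f_n-f\|_q^q\lesssim\inf_{\mathcal P}\big\{B(\mathcal P)+\Lambda_n(D(\mathcal P)/n)^{q/2}\big\}\le\Lambda_nR_n(f),$$
*for all $f\in\mathcal F$ and $n\ge A+4$.*

For $q<2$, the algorithm is thus minimax, up to a single constant, over all the classes $\mathcal F(\mathcal P,\epsilon)$ at once. Knowing where $f$ is rough would be worth only a constant factor. For $q=2$ it would be worth a logarithm, and for $q>2$ a power of $n$.

Since $D(\mathcal P)\le\#\mathcal P$, for $q<2$ we also keep the usual rates over standard classes, and for $q=2$ we keep them up to a logarithm. For example, the approximation theorem of Birman and Solomyak (1967) gives $R_n(f)\lesssim n^{-qs/(2s+d)}$ for $f\in\mathcal F$ in a Sobolev ball $W^{s,r}$, when $s\le N$ and $s/d>1/r-1/q$. Here the constant depends also on the ball.

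The algorithm can also report its own accuracy.

**Theorem 7.** *In the setting of Theorem 6, let $\alpha\in(0,1)$. From the unused observations, we can construct a radius $\hat r$ such that, for all $f\in\mathcal F$,*
$$\mathbb P(\|\hat f_n-f\|_q\le\hat r)\ge1-\alpha,\qquad\mathbb E\hat r^{\,q}\lesssim\alpha^{-1}\Lambda_nR_n(f).$$

Under a uniform design, an honest $L^2$ ball must have radius at least of order $n^{-1/4}$, even at $f=0$ (Li, 1989). Adaptation then requires restrictions on the parameter space (Robins and van der Vaart, 2006; Bull and Nickl, 2013). Here we need only boundedness.

### 3.4 Piecewise-smooth functions

We now take $q=2$ and $d\ge2$, and turn to the classes of Castro, Willett and Nowak (2006).

**Definition 8.** Call a closed set $\Gamma\subseteq[0,1]^d$ a *$\beta$-boundary* if, for each $r\in(0,1]$, it can be covered by at most $\beta r^{1-d}$ balls of diameter $r$. The class $PC(\beta)$ contains those $f\in\mathcal F$ which, for some $\beta$-boundary $\Gamma$, are constant on each cube disjoint from $\Gamma$. The class $PS^s(\beta)$ is defined likewise, but requires $f$ to have $s$-Hölder norm at most $M$ on each such cube.

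The boundary may have cusps, thin sheets or many components, and the jumps across it may be arbitrarily small.

**Theorem 9.** *Let $d\ge2$, $s>0$, and let $\beta$ exceed a constant depending only on $d$. As $n\to\infty$, the minimax value of $\mathbb E\|\hat f_n-f\|_2^2$ over adaptive-sensing algorithms has exact order*

1. *$n^{-2s/(2s+d)}+n^{-1/(d-1)}$ over $PS^s(\beta)$;*
2. *$n^{-1/(d-1)}$ over $PC(\beta)$, if $d\ge3$;*
3. *$(\log n)^3/n$ over $PC(\beta)$, if $d=2$.*

*The constants may depend also on $s$ and $\beta$. Algorithm 1, with $N\ge2$ and $p=2-1/(2N)$, attains the first two rates for all $s\le N$ and all $\beta$. With $p=2$, it attains the third.*

For a fixed design, the boundary contributes a term of order at least $n^{-1/d}$ (Castro, Willett and Nowak, 2006). With adaptive sensing in two dimensions, part 1 shows that edges do not affect the rate for smooth images at all. Part 3 gives a natural class on which Theorem 6 is sharp, including its logarithm.

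## 4 Implementation

Algorithm 1 needs $O(n)$ arithmetic operations, and depends on $n$ only through the time at which it stops. It requires $\sigma$ and $M$ to be known. Some dependence on $M/\sigma$ in Theorem 6 is unavoidable: Lemmas 10 and 11(ii) below force a risk of order $M^q/n$ at functions whose ideal risk is $O(n^{-q/2})$, uniformly in $M$.

We have not tried to optimise $A$ or the other constants, and make no claims about performance in small samples.

## Appendix A Proofs

We treat in turn the comparison with free knots, the lower bounds, and the analysis of Algorithm 1. Throughout, $C$ is a constant which may change between uses. We will often use that, for disjoint $Q_i\subseteq Q$,
$$\sum_iB(Q_i)\le B(Q).\tag{2}$$

### A.1 Results on the ideal risk

*Proof of Proposition 2.* Let $\mathcal I$ be a partition into $K$ intervals, which we may take half-open. Starting from $[0,1)$, split each dyadic interval of level less than $J$ which is not contained in a member of $\mathcal I$. Call the result $\mathcal P$.

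Apart from at most $K$ intervals of level $J$, each member of $\mathcal P$ is a maximal dyadic subinterval of some $I\in\mathcal I$. Each $I$ has at most two of these of any given length. Hence
$$W(\mathcal P)\le\frac{2W(\mathcal I)}{1-2^{-\gamma}}+K2^{-J\gamma},\qquad B(\mathcal P)\le B(\mathcal I)+KM^q2^{-J},$$
and we let $J\to\infty$. ∎

### A.2 Negative results

All our lower bounds use one form of Assouad's argument, applied to adaptive designs as in Arias-Castro, Candès and Davenport (2013) and Bull (2013).

Let $g$ be drawn at random from a finite set of functions vanishing outside a cube $Q$. Given an algorithm, let $\mathbb P_0$ be the joint law of its data and internal randomisation when $f=0$. Let $\mathbb P_1$ be the law when $f=g$, averaged over $g$. We say $g$ is *$\tau$-hidden in $Q$* if the total-variation distance satisfies $\mathrm{TV}(\mathbb P_0,\mathbb P_1)\le\frac12$, for every algorithm which, under $\mathbb P_0$, places on average at most $\tau$ points in $Q$.

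**Lemma 10.** *Let $Q_1,\dots,Q_K$ be disjoint cubes, and let $g_i$ be $\tau_i$-hidden in $Q_i$. Suppose $\|g_i\|_q^q=\Delta_i$ is non-random, and $\Delta_i/\tau_i$ does not depend on $i$. Draw $f=\sum_i\omega_ig_i$, with the $\omega_i$ uniform on $\{0,1\}$, and all variables independent. If an algorithm places on average at most $\frac14\sum_i\tau_i$ points in $\bigcup_iQ_i$, then its average risk satisfies*
$$\mathbb E\|\hat f_n-f\|_q^q\ge2^{-q-3}\sum_i\Delta_i.$$
*In particular, this holds for every algorithm if $\sum_i\tau_i\ge4n$.*

*Proof.* Let $t_i$ be the expected number of points in $Q_i$, given $\omega_i=0$. This is at most twice the unconditional expectation, so $\sum t_i\le\frac12\sum\tau_i$. The indices with $t_i\le\tau_i$ therefore carry at least half of $\sum\tau_i$, and hence of $\sum\Delta_i$.

Fix such an $i$. We may regard $\sum_{l\ne i}\omega_lg_l$ as internal randomisation, added to the observations by the algorithm. The laws of $\hat f_n$ given $\omega_i=0$ and $\omega_i=1$ are thus within $\frac12$ in total variation. So the guess
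$$\hat\omega_i:=1\Big(\int_{Q_i}|\hat f_n|^q\ge2^{-q}\Delta_i\Big)$$
is wrong with probability at least $\frac14$. When it is wrong, the triangle inequality gives $\int_{Q_i}|\hat f_n-f|^q\ge2^{-q}\Delta_i$. We conclude by summing over $i$. ∎

We will need three kinds of hidden function. The third is the source of the logarithm at $q=2$. Its scale is unknown, and its random signs stop a search at one scale from being useful at another.

**Lemma 11.** *Let $Q$ be a dyadic cube.*

*(i) A non-random $g$ vanishing outside $Q$, with $|g|\le h$, is $h^{-2}$-hidden in $Q$.*

*(ii) If $R$ is uniform among $K$ disjoint subcubes of $Q$, then $M1_R$ is $(K/2)$-hidden in $Q$.*

*(iii) Let $l\ge1$ be an integer, and $\delta>0$. Call the descendants of $Q$ lying $3l$ levels below it cells. Draw $i$ uniformly from $\{2l+1,\dots,3l\}$, and then $R$ uniformly among the descendants $i$ levels below $Q$. Let $g=\pm\delta2^{id/2}$ on the cells in $R$, with independent uniform signs, and $g=0$ elsewhere. Then $\|g\|_2^2=\delta^2|Q|$, and $g$ is $l/(64\delta^2)$-hidden in $Q$.*

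*Proof.* In (i), the Kullback–Leibler divergence from $\mathbb P_0$ to $\mathbb P_1$ is $\frac12\mathbb E_0\sum_kg(x_k)^2\le\frac12$, and we apply Pinsker's inequality. In (ii), given $R$, the two experiments agree until a point falls in $R$. Hence $\mathrm{TV}\le K^{-1}\sum_R\mathbb P_0(R\text{ is sampled})\le\frac12$.

For (iii), first fix $i$ and $R$. Let $\mathbb P_R$ be the law averaged over the signs, $h:=\delta2^{id/2}$, and $t_F$ the number of points in the cell $F$. Define
$$I_R:=\sum_{F\subseteq R}\mathbb E_0\min(h^2t_F,1)^2.$$
Halt the algorithm just before any cell in $R$ would receive more than $h^{-2}$ points. Under $\mathbb P_0$, this happens with probability at most $I_R$. So $\mathrm{TV}(\mathbb P_0,\mathbb P_R)$ is at most $I_R$ plus the distance between the halted experiments.

In the halted experiment, let $t_F'\le\min(t_F,h^{-2})$ be the number of observations in $F\subseteq R$, and $U_F$ their sum. The likelihood ratio is
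$$\prod_{F\subseteq R}e^{-h^2t_F'/2}\cosh(hU_F).$$
Under $\mathbb P_0$, the running values of $U_F^2-t_F'$ and $U_F^4-6t_F'U_F^2+3t_F'^2$ are martingales. Thus $\mathbb E_0U_F^2=\mathbb E_0t_F'$, and $\mathbb E_0U_F^4\le6\mathbb E_0t_F'U_F^2$. By Cauchy–Schwarz, the latter gives $\mathbb E_0U_F^4\le36\mathbb E_0t_F'^2$. As $\log\cosh x\ge x^2/2-x^4/12$, the divergence between the halted experiments is at most
$$\sum_{F\subseteq R}h^4\mathbb E_0U_F^4/12\le3I_R.$$
Pinsker's inequality then gives $\mathrm{TV}(\mathbb P_0,\mathbb P_R)\le I_R+(3I_R/2)^{1/2}$.

We now average over $i$ and $R$. Given $i$, a cell lies in $R$ with probability $2^{-id}$. For any $x\ge0$, summing two geometric series shows that $\sum_i\min(x^22^{id},2^{-id})\le4x$. The average of $I_R$ is therefore
$$\frac1l\sum_F\mathbb E_0\sum_i\min\big((\delta^2t_F)^22^{id},2^{-id}\big)\le\frac{4\delta^2}l\sum_F\mathbb E_0t_F\le\frac1{16}.$$
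By convexity of total variation, and Jensen's inequality, $\mathrm{TV}(\mathbb P_0,\mathbb P_1)\le\frac1{16}+(\frac3{32})^{1/2}<\frac12$. ∎

We can now prove the lower bounds by choosing suitable cubes.

*Proof of Theorem 3.* Let $\mathcal P_J$ be obtained from $\mathcal P$ by merging all cubes of level above $J$ into their level-$J$ ancestors. Using the efforts of stage $J$, set
$$\Sigma_J:=\sum_{Q\in\mathcal P_J}m_Q=\lambda_J^{-\gamma}W(\mathcal P_J).$$
Then $\Sigma_0=1$, $\Sigma_{J+1}\le2^d\Sigma_J$, and $\Sigma_J\to\infty$. The least $J$ with $\Sigma_J\ge4M^2n$ thus has $\Sigma_J\asymp n$.

For $Q\in\mathcal P_J$, we have $m_Q\ge1$. The function $g_Q:=Mm_Q^{-1/2}1_Q$ is $(m_Q/M^2)$-hidden in $Q$, and by (1), $\|g_Q\|_q^q=M^q\lambda_Jm_Q$. Sums of these functions lie in $\mathcal F(\mathcal P,0)$, so Lemma 10 gives a maximal risk $\gtrsim\lambda_Jn$.

We may assume $\epsilon\le M^q$, as larger values give the same class. If $\epsilon>0$, applying Lemmas 10 and 11(i) to the functions $\epsilon^{1/q}1_Q$, over all cubes of a high enough level, also gives a maximal risk $\gtrsim\epsilon$.

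Finally, $\#\mathcal P_J\le\Sigma_J$, so any $f\in\mathcal F(\mathcal P,\epsilon)$ has
$$R_n(f)\le B(\mathcal P_J)+W(\mathcal P_J)^{1/\gamma}n^{-q/2}\le\epsilon+M^q\lambda_J\Sigma_J+\lambda_J\Sigma_J^{1/\gamma}n^{-q/2}\lesssim\epsilon+\lambda_Jn.\qquad∎$$

For the next two proofs, suppose $f$ vanishes outside a dyadic cube $R$, and is constant on each of $K$ equal dyadic cubes partitioning $R$. Split the strict ancestors of $R$, and divide $R$ into those $K$ cubes. The resulting partition has no bias, and $W\le\sum_{j\ge1}2^{d-jd\gamma}+K^{1-\gamma}|R|^\gamma$. Hence
$$K^{1-\gamma}|R|^\gamma\lesssim1\quad\Longrightarrow\quad R_n(f)\lesssim n^{-q/2}.\tag{3}$$

*Proof of Theorem 4.* Choose a level whose cubes have volume $v\asymp n^{-(1-\gamma)}$. One such cube $R$ receives on average at most $nv$ points, whatever $f$ may be. Divide it into $K\asymp nv$ equal dyadic cubes $Q$, with $K\ge4M^2nv$. Lemmas 10 and 11(i), applied to the functions $M1_Q$, give an average risk $\gtrsim v$.

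As $K^{1-\gamma}v^\gamma\asymp1$, every function involved satisfies (3). The ratio of risks is thus $\gtrsim vn^{q/2}\asymp n^{q^2/(2q+4)}$. ∎

*Proof of Theorem 5.* We apply Lemma 10 to the single cube $[0,1)^d$, with a $4n$-hidden function $g$.

If $q<2$, take the constant $g=(4n)^{-1/2}$, giving a risk $\gtrsim n^{-q/2}$. If $q>2$, use Lemma 11(ii), with a partition into $K\asymp n$ equal dyadic cubes, $K\ge8n$. This gives a risk $\gtrsim1/n$.

If $q=2$, use Lemma 11(iii), with $l=\lfloor\log_2(n)/(6d)\rfloor$ and $\delta^2=l/(256n)$. For $n$ large, $g^2\le\delta^2n^{1/2}\le M^2$, and the risk is $\gtrsim\log(n)/n$. The cube $R$ has volume at most $2^{-2ld}$, and contains at most $2^{ld}$ cells.

In each case, (3) applies to every function involved, and the result follows. ∎

*Proof of Theorem 9, lower bounds.* The first two constructions are standard. Take a smooth bump, of height a small multiple of $2^{-js}$, inside each cube of level $j$. With $2^{j(2s+d)}$ a large multiple of $n$, Lemmas 10 and 11(i) give the bound $n^{-2s/(2s+d)}$ over $PS^s(\beta)$.

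Next, take the functions $M1_Q$, for the $2^{j(d-1)}$ cubes of level $j$ along one face of $[0,1)^d$. The boundaries of these cubes form a $\beta$-boundary, for $\beta$ large. With $2^{j(d-1)}$ a large multiple of $n$, we obtain the bound $2^{-j}\asymp n^{-1/(d-1)}$ over $PC(\beta)\subseteq PS^s(\beta)$.

Finally, let $d=2$ and $l=\lfloor\log_2(n)/8\rfloor$. Consider the disjoint dyadic squares
$$2^{-j}\big([k,k+1)\times[1,2)\big),\qquad1\le j\le l,\quad0\le k<2^j.$$
In each, place the function of Lemma 11(iii), with $\delta_j^2=l^22^j/(256n)$. It is $\tau_j$-hidden, with squared norm $\Delta_j$, where
$$\tau_j=\frac{4n2^{-j}}l,\qquad\Delta_j=\frac{l^22^{-j}}{256n}.$$
The ratio $\Delta_j/\tau_j$ is constant, and the $\tau_j$ sum over all squares to $4n$. Lemma 10 thus gives a risk $\gtrsim l^3/n$.

It remains to check that these functions lie in $PC(\beta)$. Their squares are at most $l^22^{7l}/n\le M^2$, for $n$ large. Let $\Gamma$ be the union of the boundaries of the cells in the chosen cubes $R$. A square of level $j$ contributes a connected set, of length at most $4^l\cdot4\cdot2^{-j-3l}=4\cdot2^{-j-l}$. The total length is thus at most $4l2^{-l}\le2$.

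Given $r\in(0,1]$, the squares with $2^{-j}\le r$ lie in a strip of width $2r$, which is covered by $O(1/r)$ balls of diameter $r$. There are $O(1/r)$ other squares, and a connected set of length $\ell$ is covered by $O(1+\ell/r)$ balls. So $\Gamma$ is a $\beta$-boundary, for an absolute constant $\beta$. ∎

### A.3 Constructive results

We analyse Algorithm 1 from the inside out, considering a probe, a test, a visit, a stage, and finally the whole procedure. Throughout, $f\in\mathcal F$. Until $A$ is fixed in Lemma 14, constants do not depend on it.

**Lemma 12.** *A probe of $\tilde f$ on $Q$, with effort $m$, fires with probability*
$$\pi\asymp m^{-p/2}+\|f-\tilde f\|_{p,Q}^p.$$
*It uses at most $m$ observations, and on average at most $Cc(m)\pi$.*

*Proof.* Let $k:=\lfloor\log_4m\rfloor$, and $\psi(u):=\mathbb P(|N(u,1)|>z)$. The function $\psi$ is smooth and even, has minimum $\psi(0)=2^{-p}$, and tends to 1 at a Gaussian rate. Hence
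$$2^{-p}\le\psi(u)\le2^{-p}e^{Cu^2}\quad(|u|\le1),\qquad e^{-C/u^2}\le\psi(u)\le1\quad(|u|>1).$$
Given $x$, set $y:=|f(x)-\tilde f(x)|\le2M$. The probe survives its first $i$ rounds with probability $\prod_{l<i}\psi(2^ly)$. Let $i'$ be the number of $l\in\{0,\dots,i-1\}$ with $2^ly\le1$. The exponents $Cu^2$ and $C/u^2$ sum geometrically, so
$$\prod_{l<i}\psi(2^ly)\asymp2^{-i'p}\asymp2^{-ip}+y^p.$$
Taking $i=k$, and averaging over $x$, gives the first claim.

The number of observations is at most $\sum_{i<k}4^i\le m$. Its mean is at most a constant times
$$\sum_{i<k}2^{i(2-p)}+m\|f-\tilde f\|_{p,Q}^p.$$
In each of the cases $p<2$, $p=2$ and $p>2$, the sum here is $\lesssim c(m)m^{-p/2}$. As $m\le c(m)$, the result follows. ∎

We next show that a test accepts with probability inversely proportional to the error, despite the limit on its observations.

**Lemma 13.** *Let $\theta:=1+m^{p/2}\|f-\tilde f\|_{p,Q}^p$. For $A$ large, a test of $\tilde f$, with effort $m$, accepts with a probability $a$ satisfying*
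$$(1+C\theta/A)^{-1}\le a\le CA/\theta.$$

*Proof.* First remove the limit on observations. Summing a geometric series, the test then accepts with probability
$$a_0=(1+\pi m^{p/2}/A)^{-1},$$
where $\pi m^{p/2}\asymp\theta$ by Lemma 12. As $a\le a_0$, this proves the upper bound.

Let $T$ be the number of observations the unlimited test uses. Its $l$th probe takes place with probability at most $(1-\pi)^{l-1}$, and then has mean cost at most $Cc(m)\pi$. Whatever happens during that probe, the conditional probability of later acceptance is at most $a_0$. So
$$\mathbb E[T1(\text{accept})]\le\sum_{l\ge1}(1-\pi)^{l-1}Cc(m)\pi a_0=Cc(m)a_0.$$
By Markov's inequality, imposing the limit $Ac(m)$ leaves $a\ge(1-C/A)a_0$. Since $\theta\ge1$, the lower bound follows for $A\ge2C$. ∎

We now include the fit. Let $b:=2^{d(1-\gamma)}>1$, so that the children of a cube $Q$ have total effort $bm_Q$. Also define
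$$w_Q:=m_Q^{1/2}\inf_{\deg P<N}\|f-P\|_{\infty,Q}.$$

**Lemma 14.** *We can fix $A$ so that, for every visit to a cube $Q$ in a stage $J$, the probability of acceptance $a_Q$ satisfies*
$$(1-a_Q)m_Q\le\frac{a_Q}{4b}\Big(m_Q+\frac{B(Q)}{\lambda_J}\Big).\tag{4}$$
*Furthermore,*
$$\rho_Q:=\mathbb E\Big[1(Q\text{ accepted})\int_Q|f-\hat f_Q|^q\Big]\lesssim\lambda_Jm_Q(1+w_Q)^{q-p}.\tag{5}$$

*Proof.* If $Q$ has level $J$, then $a_Q=m_Q=1$ and $\rho_Q\le(2M)^q\lambda_J$, so we may assume it does not. Write $m=m_Q$ and $g=f-\hat f_Q$.

Let $\Pi$ be the orthogonal projection onto the span of the $\phi_l$. These functions are bounded uniformly in $Q$, so $\Pi$ is bounded in every norm $\|\cdot\|_{u,Q}$. Each coefficient of $\tilde P-\Pi f$ is a mean of $\lfloor m\rfloor$ centred i.i.d. variables, with bounded moments of each order. Thus $\zeta:=m^{1/2}\|\tilde P-\Pi f\|_{\infty,Q}$ has $\mathbb E\zeta^q\lesssim1$. Truncation can only reduce the error, so for $u\in\{q,\infty\}$,
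$$\|g\|_{u,Q}\le C\inf_{\deg P<N}\|f-P\|_{u,Q}+m^{-1/2}\zeta.\tag{6}$$

Apply Lemma 13 conditionally on the fit. Since $p\le q$, (6) and (1) give
$$\mathbb E\theta\le2+m^{q/2}\mathbb E\|g\|_{q,Q}^q\lesssim1+\frac{B(Q)}{\lambda_Jm}.$$
By Jensen's inequality, $a_Q\ge(1+C\mathbb E\theta/A)^{-1}$, so $1-a_Q\le Ca_Q\mathbb E\theta/A$. This proves (4) for a large enough $A$, which we now fix.

For (5), note that $\int_Q|g|^q\le|Q|m^{-p/2}\theta\|g\|_{\infty,Q}^{q-p}$. Multiplying by the conditional probability of acceptance, which is $\lesssim1/\theta$, and using (1), we obtain
$$\rho_Q\lesssim\lambda_Jm\,\mathbb E\big(m^{1/2}\|g\|_{\infty,Q}\big)^{q-p}.$$
The claim then follows from (6). ∎

To study whole stages, generate the outcome of a visit independently for every pair $(J,Q)$, with $Q$ of level at most $J$, whether or not that visit takes place. Let $\mathcal T_J$ be the set of cubes whose strict ancestors are all rejected in stage $J$. These are the cubes the stage would visit if never stopped, and its effort would be
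$$S_J:=\sum_{Q\in\mathcal T_J}m_Q.$$
The key step is to compare $S_J$ with the corresponding quantity for an arbitrary partition,
$$L_J(\mathcal P):=\lambda_J^{-1}B(\mathcal P)+\lambda_J^{-\gamma}W(\mathcal P).$$

**Lemma 15.** *For every partition $\mathcal P$, stage $J$ and $u\ge0$,*
$$\mathbb P\big(S_J>C(1+u)L_J(\mathcal P)\big)\le e^{-u}.$$

*Proof.* Write $\lambda,L,W$ for $\lambda_J,L_J(\mathcal P),W(\mathcal P)$. Every dyadic cube is either *upper*, strictly containing a member of $\mathcal P$, or *lower*, contained in one.

Let $U$ be the sum of $m_Q=(|Q|/\lambda)^\gamma$ over all upper cubes, of any level. The root and the children of upper cubes are exactly the upper cubes and the members of $\mathcal P$. So $\lambda^{-\gamma}+bU=U+\lambda^{-\gamma}W$, and hence $\lambda^{-\gamma}+bU\le\frac b{b-1}L$. Likewise, $\mathcal T_J$ consists of the root and the children of its rejected cubes. Therefore
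$$S_J\le\frac b{b-1}L+b\sum_{\substack{Q\in\mathcal T_J\\ \text{lower, rejected}}}m_Q.\tag{7}$$

For a lower cube $Q$ of level at most $J$, set
$$y_Q:=\frac{m_Q+B(Q)/\lambda}{4b},\qquad X_Q:=m_Q1(Q\text{ rejected})-2y_Q1(Q\text{ accepted}).$$
By (2), and as $W\ge1$, we have $m_Q+B(Q)/\lambda\le L$. With $t:=1/(4L)$, both $tm_Q$ and $2ty_Q$ thus lie in $[0,\frac14]$. On this interval, $e^x\le1+\frac43x$ and $e^{-x}\le1-\frac23x$. Hence, by (4),
$$\mathbb Ee^{tX_Q}\le1+\tfrac43t\big((1-a_Q)m_Q-a_Qy_Q\big)\le1.$$
Let $X$ be the sum of $X_Q$ over the lower cubes in $\mathcal T_J$. Whether $Q\in\mathcal T_J$ depends only on outcomes at coarser levels. Conditioning level by level, we find $\mathbb Ee^{tX}\le1$, so
$$\mathbb P(X>4uL)\le e^{-u}.$$

The accepted cubes in $\mathcal T_J$ are disjoint. By (2), the lower ones have total bias at most $B(\mathcal P)$. The sum in (7) is therefore at most $X+(S_J+L)/(2b)$. Substituting and rearranging gives $S_J\le CL+2bX$, as required. ∎

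We can now bound the risk. Some care is needed, as the last completed stage is random, and depends on the fits. If $p=q$, set $H_J:=0$. Otherwise, set
$$H_J:=\sum_{Q:\,w_Q>1}m_Qw_Q^{q-p},$$
summing over cubes of level at most $J$, with the efforts of stage $J$.

**Lemma 16.** *If a partition $\mathcal P$ and stage $J_0$ satisfy $L_{J_0}(\mathcal P)\le2\bar n$, then*
$$\mathbb E\|\hat f_n-f\|_q^q\lesssim\lambda_{J_0}\bar n+\sum_{J\ge0}\lambda_JH_J\min(1,\lambda_{J_0}/\lambda_J)^2.$$

*Proof.* Let $\bar S_J:=S_0+\dots+S_J$. The last completed stage $\hat J$ is determined by $\bar S_{\hat J}\le\bar n<\bar S_{\hat J+1}$.

Fix a pair $(J,Q)$. Let $V_Q$ be the event that the algorithm makes this visit before stopping. Let $\bar S^Q$ be the value $\bar S_{J+1}$ would take if the decision at $(J,Q)$ were replaced by acceptance. Neither $V_Q$ nor $\bar S^Q$ depends on the outcome at $(J,Q)$. Moreover, $\bar S^Q\le\bar S_{J+1}$, with equality if $Q$ is accepted. By independence,
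$$\mathbb E\big[\|\hat f_n-f\|_q^q1(\hat J=J)\big]\le\sum_Q\rho_Q\,\mathbb P(V_Q,\ \bar S^Q>\bar n)\le\mathbb E\Big[1(\bar S_{J+1}>\bar n)\sum_Q\rho_Q1(V_Q)\Big].$$
We always have $\sum_Qm_Q1(V_Q)\le\bar n$, so by (5), the inner sum is $\lesssim\lambda_J(\bar n+H_J)$. Thus
$$\mathbb E\|\hat f_n-f\|_q^q\lesssim\sum_{J\ge0}\lambda_J(\bar n+H_J)\,\mathbb P(\bar S_{J+1}>\bar n).\tag{8}$$

Write $L_J=L_J(\mathcal P)$. From its definition, $L_{J+1}\le2^dL_J$, and $L_I\le(\lambda_J/\lambda_I)^\gamma L_J$ for $I\le J$. Lemma 15 and Minkowski's inequality then give $\mathbb E\bar S_{J+1}^{2/\gamma}\lesssim L_J^{2/\gamma}$. For $J\le J_0$, it follows that
$$\mathbb P(\bar S_{J+1}>\bar n)\lesssim(L_J/\bar n)^{2/\gamma}\lesssim(\lambda_{J_0}/\lambda_J)^2.$$
For $J>J_0$, we bound this probability by 1. As $\sum_J\lambda_J\min(1,\lambda_{J_0}/\lambda_J)^2\lesssim\lambda_{J_0}$, the result follows from (8). ∎

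The upper bounds now follow by choosing $J_0$.

*Proof of Theorem 6.* Given $\mathcal P$, set
$$\lambda_*:=B(\mathcal P)/\bar n+(W(\mathcal P)/\bar n)^{1/\gamma}.$$
If $\lambda_*\le1$, choose $J_0$ with $\lambda_*\le\lambda_{J_0}<2^d\lambda_*$. Then $L_{J_0}(\mathcal P)\le2\bar n$, and by Lemma 16, the risk is $\lesssim\lambda_*\bar n$. If $\lambda_*>1$, the same bound holds, since the loss is at most $(2M)^q$. Now
$$\lambda_*\bar n=B(\mathcal P)+(D(\mathcal P)/\bar n)^{q/2}.$$
In the cases $q<2$, $q=2$ and $q>2$, we have $\bar n\asymp n$, $n/\log(en)$ and $n^{2/q}$ respectively. So $(n/\bar n)^{q/2}\asymp\Lambda_n$, and we take the infimum over $\mathcal P$. ∎

*Proof of Theorem 7.* Condition on $\hat f_n$, and probe it repeatedly on $[0,1)^d$, with effort $\bar n$. Write $c=c(\bar n)$. Stop after $G$ probes, as soon as two have fired, or more than $2c$ observations have been used. By Lemma 12, this takes at most $3c$ observations. The firing probability satisfies
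$$\pi\asymp\bar n^{-q/2}+\|\hat f_n-f\|_q^q,$$
so $\|\hat f_n-f\|_q^q\le C_1\pi$ for a constant $C_1$. Define $\hat r^{\,q}:=2C_1/(\alpha G)$. Since $\mathbb EG\le2/\pi$, the coverage follows from Markov's inequality.

For the size, let $T_i\le c$ be the cost of the $i$th probe. If $\sum_{i\le t}T_i>2c$, then $\sum_{i\ne j\le t}T_iT_j>2c^2$. By Lemma 12 and Markov's inequality, this has probability $\lesssim(t\pi)^2$. The probability of two firings in $t$ probes is also at most $(t\pi)^2$. Hence
$$\mathbb E[1/G]=\int_0^\infty\mathbb P(G\le t)\,t^{-2}\,dt\lesssim\int_0^\infty\min(\pi^2,t^{-2})\,dt=2\pi.$$
We now average over $\hat f_n$, using Theorem 6 and the bound $\bar n^{-q/2}\lesssim\Lambda_nR_n(f)$. ∎

*Proof of Theorem 9, upper bounds.* Here $q=2$ and $\gamma=\frac12$, and constants may depend on $s$ and $\beta$. Call a dyadic cube *singular* if it meets $\Gamma$. There are $O(2^{j(d-1)})$ singular cubes of level $j$.

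For part 3, let $\mathcal P$ be obtained by splitting all singular squares of level less than $J=\lceil\log_2n\rceil$. Then
$$B(\mathcal P)\lesssim2^{-J},\qquad W(\mathcal P)\lesssim\sum_{j\le J}2^j2^{-j}\lesssim\log n,$$
and Theorem 6 gives the rate $(\log n)^3/n$.

Part 2 follows from part 1, since $PC(\beta)\subseteq PS^2(\beta)$, and $4/(4+d)\ge1/(d-1)$ for $d\ge3$.

For part 1, we have $p<2$, so $\bar n\asymp n$. Set
$$\eta:=2-p=\frac1{2N},\qquad\nu:=\max\Big(\frac{2s+d}{4s+d},\frac{d-1}d\Big)<1.$$
We claim that, for each $J$, there is a partition $\mathcal P_J$ with
$$L_J(\mathcal P_J)+H_J\le C\lambda_J^{-\nu}.\tag{9}$$
Given this, for $n$ large let $J_0$ be the largest stage with $C\lambda_{J_0}^{-\nu}\le2\bar n$. Lemma 16 then bounds the risk by a constant times
$$\lambda_{J_0}^{1-\nu}\asymp n^{1-1/\nu}\asymp n^{-2s/(2s+d)}+n^{-1/(d-1)}.$$

To prove (9), write $m_j:=2^{(J-j)d/2}$ for the effort at level $j$. Let $j_*:=Jd/(4s+d)$, so that
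$$m_{j_*}=2^{2sj_*},\qquad2^{j_*d}m_{j_*}=\lambda_J^{-1}2^{-2sj_*}=\lambda_J^{-(2s+d)/(4s+d)}\le\lambda_J^{-\nu}.\tag{10}$$
We will also need that
$$\sum_{j=0}^J2^{j(d-1)}m_j^{1+\eta/2}\lesssim\lambda_J^{-\nu}.\tag{11}$$
This series is geometric, with ratio $2^{d/2-1-\eta d/4}$. If $d\ge3$, the ratio is at least $2^{1/8}$, as $\eta\le\frac12$. The sum is then of the order of its last term, $\lambda_J^{-(d-1)/d}$. If $d=2$, the ratio is less than 1, and the sum is of the order of its first term, $\lambda_J^{-1/2-\eta/4}$. Since $\eta/4\le1/(4s+2)\le\nu-\frac12$, (11) holds in this case too.

Let $\mathcal P_J$ be obtained by splitting all cubes of level less than $j_*$, and all singular cubes of level less than $J$. On a non-singular cube of level $j$, Taylor's theorem gives a polynomial of degree less than $N$ within $O(2^{-js})$ of $f$. Hence
$$B(\mathcal P_J)\lesssim2^{-2sj_*}+2^{-J}\lesssim\lambda_J^{1-\nu}.$$
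Each member of $\mathcal P_J$ either has level $\lceil j_*\rceil$, or is a child of a singular cube. By (10) and (11), their efforts sum to $\lambda_J^{-1/2}W(\mathcal P_J)\lesssim\lambda_J^{-\nu}$. This bounds $L_J(\mathcal P_J)$.

It remains to bound $H_J$. A singular cube of level $j$ has $w_Q\le Mm_j^{1/2}$, so these cubes are controlled by (11). A non-singular cube has
$$w_Q\lesssim2^{-js}m_j^{1/2}=2^{(j_*-j)(s+d/4)},$$
so $w_Q>1$ only if $j\le j_*+C$. Such cubes contribute at most a constant times
$$2^{j_*d}m_{j_*}\sum_{j\le j_*+C}2^{-(j_*-j)(d/2-\eta(s+d/4))}.$$
As $\eta(s+d/4)\le\frac12+\frac d8<\frac d2$, the last sum is bounded. By (10), this proves (9). ∎
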